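# The optimal approximation ratio for submodular maximization over sliding windows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study monotone submodular maximization under a cardinality constraint $k$ over the last $W$ elements of a stream. The best known ratio with memory polylogarithmic in $W$ was $1/3-\varepsilon$, and the only known barrier was the insertion-only barrier of $1/2$. We characterize the optimal ratio $\alpha^*$ by an explicit family of linear programs and prove $0.46\le\alpha^*<0.483$. A deterministic algorithm achieves $\alpha^*-\varepsilon$ with memory near-linear in $k$ and independent of $W$. Every algorithm achieving $\alpha^*+\varepsilon$ must store $\Omega(\sqrt W/k)$ elements. In particular, sliding windows are strictly harder than insertion-only streams.

## 1. Introduction

**Model.** Let $f$ be monotone and submodular with $f(\emptyset)=0$, and write $f(A\mid B)=f(A\cup B)-f(B)$. Distinct elements $e_1,e_2,\dots$ arrive one at a time. Put $E[s,t]=\{e_s,\dots,e_t\}$ and $E[s,t)=E[s,t-1]$. Let $\mathrm{OPT}(s,t)$ be the largest value of a set of at most $k$ elements of $E[s,t]$.

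After each arrival, the algorithm must output at most $k$ of the last $W$ elements. It may evaluate $f$ on any set formed from stored elements and the current element, and it may output only such elements. As in [1], singleton values are positive, and $\Phi$ is the ratio of the largest to the smallest.

**Previous results.** Epasto, Lattanzi, Vassilvitskii and Zadimoghaddam [1] obtained two results:

- ratio $1/3-\varepsilon$, with memory $O(k\log^2(k\Phi)/\varepsilon^2)$ and $O(\log^2(k\Phi)/\varepsilon^2)$ oracle calls per arrival;
- ratio $1/2-\varepsilon$, with memory $O(k^2\sqrt W\log(k\Phi)/\varepsilon)$.

Chen, Nguyen and Zhang [2] obtained $1/4-\varepsilon$ by a general reduction, and Borassi et al. [3] gave another general framework. We know of no earlier ratio above $1/3$ with memory polylogarithmic in $W$.

In insertion-only streams, $1/2-\varepsilon$ is achievable [4] and $1/2$ is optimal [5, 6]. Fully dynamic algorithms also reach $1/2-\varepsilon$ [7], but they keep all live elements.

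**New results.** The constant $\alpha^*$ is defined in Section 2.

**Theorem 1.** For every $\varepsilon>0$ there is a deterministic algorithm that stores $O_\varepsilon(k\log(2k\Phi))$ elements and numbers, and makes $O_\varepsilon(\log(2k\Phi))$ oracle calls per arrival and per query. At any time $t$, given any $s\le t$, it returns at most $k$ elements of $E[s,t]$ with value at least $(\alpha^*-\varepsilon)\mathrm{OPT}(s,t)$. It needs to know neither $W$ nor $\Phi$.

**Theorem 2.** For every $\varepsilon>0$, all sufficiently large $k$, and all $W$, any randomized sliding-window algorithm with expected ratio $\alpha^*+\varepsilon$ must store at least $\frac{\varepsilon}{8}\lfloor\sqrt W/k\rfloor$ elements. This holds with $\Phi=O_\varepsilon(1)$, even if time, oracle calls and auxiliary memory are unlimited.

**Theorem 3.** $0.46\le\alpha^*<0.483$.

Theorems 1 and 3 raise the ratio in the main theorem of [1] from $1/3-\varepsilon$ to at least $0.46-\varepsilon$. For fixed $\varepsilon$, they also save a logarithmic factor in both resource bounds. Theorem 2 shows that the new ratio is optimal. It also shows that the $\sqrt W$ dependence in the second algorithm of [1] is necessary.

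There are three limitations. The constants in Theorem 1 come from Ramsey's theorem and are far too large for practical use. We have no closed form for $\alpha^*$. Theorem 2 counts stored elements, in the model above, rather than bits.

## 2. The constant $\alpha^*$

Consider functions $G(x,z,p,q)\in[0,1]$ with $x,z\in\{0,1\}$, where $p,q$ range over $\mathbb Z_{\ge0}$, over $\{0,\dots,n\}$, or over $\mathbb R_{\ge0}$. Call $G$ **admissible** if:

- $G(0,0,0,0)=0$ and $G(1,1,0,0)=1$;
- the gain from increasing any one coordinate by a fixed amount is nonnegative, and is nonincreasing in all four coordinates.

Write
$$H(q)=G(0,0,0,q),\qquad F(p)=G(1,0,p,0),\qquad M(q)=G(0,1,0,q).$$

For an integer $r\ge0$, a **profile of order $r$** is an admissible $G$ on $\{0,1\}^2\times\mathbb Z_{\ge0}^2$ such that, for all $p,q$,
$$G(0,0,p,q)=H(p+q), \tag{P1}$$
$$F(p)-G(0,0,p,0)\le r\,\big(H(p+1)-H(p)\big). \tag{P2}$$
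Its cost is $\mathrm{cost}_r(G)=\frac12\big(H(r)+M(r)\big)$. Define
$$\alpha^*=\inf\{\mathrm{cost}_r(G): r\ge0,\ G\text{ a profile of order }r\}.$$
For each $r$ this is a linear program. The function $G=z$ is always feasible, so $\alpha^*\le1/2$.

To interpret the definition, let $x$ and $z$ indicate the early and late parts of an optimal solution. Let $p$ and $q$ count samples taken before and after the start of the window. Condition (P1) says that the two kinds of samples look alike. Condition (P2) says that, on top of *expired* samples, the early part gains at most $r$ times as much as one more sample. Only *unexpired* samples can be output. This mismatch makes $\alpha^*<1/2$.

**Smoothing.** For a profile of order $r\ge1$, define for real $p,q\ge0$
$$\widetilde G(x,z,p,q)=\mathbb E\,G\big(x,z,\mathrm{Poi}(rp),\mathrm{Poi}(rq)\big),$$
with independent Poisson variables. We have $\frac{d}{dp}\mathbb E\,u(\mathrm{Poi}(rp))=r\,\mathbb E[u(\mathrm{Poi}(rp)+1)-u(\mathrm{Poi}(rp))]$ for bounded $u$. Hence $\widetilde G$ is smooth and admissible, and it satisfies (P1). By (P2) and Jensen's inequality,
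$$\widetilde F\le \widetilde H+\widetilde H',\qquad \tfrac12\big(\widetilde H(1)+\widetilde M(1)\big)\le\mathrm{cost}_r(G). \tag{1}$$

## 3. The algorithm

Like the smooth histograms of [8, 1], the algorithm keeps a bounded set of checkpoints. The new ingredient is the rule for deleting one.

Fix $\varepsilon\le1/8$ and put $\delta=\varepsilon^2/4$. Until Section 3.4, fix a guess $v>0$ and work with the monotone submodular function $g=\min\{f/v,1\}$. Call an interval **rich** if it contains a set $O$ with $|O|\le k$ and $g(O)=1$.

### 3.1 Three tools

The first tool is the threshold algorithm of [4], analyzed with two different budgets as in [1, Lemma 4.1].

**Lemma 4.** Let $V$ be monotone submodular with $V(\emptyset)=0$ and $V\le U$, and let $c\ge1$. A one-pass algorithm with $O(1+U/\delta)$ candidate sets, each of size at most $c$, maintains a candidate $C$ such that every set $X$ of elements seen so far satisfies
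$$V(X)\le V(C)+\frac{|X|}{c}\big(V(C)+\delta\big).$$
If $c=1$, the first term $V(C)$ may be omitted.

*Proof.* For each $\tau=i\delta/c$ with $1\le i\le\lfloor U/\delta\rfloor+1$, keep a set $S_\tau$. Add an arriving $e$ to $S_\tau$ if $|S_\tau|<c$ and $V(e\mid S_\tau)\ge\tau$. Let $C$ be the best of these sets.

Take the least threshold with $c\tau>V(C)$. Then $c\tau\le V(C)+\delta$, and $S_\tau$ is not full. So $V(X)\le V(S_\tau)+|X|\tau$. If $c=1$, then $S_\tau$ is empty. ∎

We call an execution of this algorithm a *run*. A run with budget $0$ holds $\emptyset$.

**Lemma 5.** For each $r\ge0$ there are an integer $n>r$, weights $w_p\ge0$ for $0\le p<n$, and reals $y_{pq}$ for $p+q\le n$, with the following property. For a function $K(p,q)$, put
$$\Lambda(K)=r\sum_p w_p\big(K(0,p+1)-K(0,p)\big)+\sum_{p+q\le n}y_{pq}\big(K(p,q)-K(0,p+q)\big).$$
Then every admissible $G$ on $\{0,1\}^2\times\{0,\dots,n\}^2$ satisfies
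$$\mathrm{cost}_r(G)+\sum_p w_p\big(G(1,0,p,0)-G(0,0,p,0)\big)\ \ge\ \alpha^*-\varepsilon+\Lambda\big(G(0,0,\cdot,\cdot)\big). \tag{2}$$

*Proof.* The admissible functions on this finite domain form a polytope. Minimize $\mathrm{cost}_r$ over it, subject to (P1) for $p+q\le n$ and (P2) for $p<n$.

As $n\to\infty$, a subsequence of minimizers converges pointwise to a profile of order $r$. Hence the minimum is at least $\alpha^*-\varepsilon$ for some $n>r$. For that $n$, linear programming duality gives multipliers for (P1) and (P2) such that (2) holds on the whole polytope. ∎

The third tool is due to Jakobsen [9]; see also [10]. We include a short proof.

**Lemma 6.** For all $d$ and $\eta>0$ there are $N$ and random integers $1\le I_1<\dots<I_d\le N$ with the following property. Whenever $J,J'\subseteq[d]$ have equal size, the subsequences $I_J$ and $I_{J'}$ have total variation distance at most $\eta$.

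*Proof.* Consider the zero-sum game in which one player picks $I$ and the other picks a $[0,1]$-valued function $\psi_{J,J'}$ for each pair $(J,J')$. The payoff is
$$\sum_{J,J'}\big(\psi_{J,J'}(I_J)-\psi_{J,J'}(I_{J'})\big).$$
For large $N$ and any choice of the functions, Ramsey's theorem gives a $d$-set on whose subsets each function varies by at most $\eta/4^d$. By the minimax theorem, some distribution of $I$ has expected payoff at most $\eta$ against all choices. Its maximum expected payoff is the sum of the total variation distances. ∎

### 3.2 A process with $N$ marks

Let $c=\max\{1,\lfloor\varepsilon k\rfloor\}$. For $0\le j\le k$, define an order $r(j)$, and define a budget $k_r$ for each order, as follows.

- If $c=1$, put $r(j)=j$ and $k_r=k-r$.
- If $c\ge2$, put $r(j)=\lceil j/c\rceil+1$ and $k_r=k-(r-2)c$.

In both cases $k_{r(j)}\ge k-j$ and $R:=r(k)\le4/\varepsilon$. By Lemma 4, a run with budget $c$ satisfies
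$$V(X)\le r(|X|)\,\big(V(C)+\delta\big)\qquad\text{for }|X|\le k. \tag{3}$$

Fix $r\le R$ and take $n,w,y,\Lambda$ from Lemma 5. Choose $\eta>0$ with $\eta\,(2r\sum w_p+\sum|y_{pq}|)\le\varepsilon$. Apply Lemma 6 with $d=4n+2$ to obtain $N=N_r$ and $I$. Read $I$ from left to right as:

1. $n$ *past pairs*;
2. one index $A$;
3. $n$ *future pairs*;
4. one index $B$.

The process reads the stream and receives *marks* at times $t_1<\dots<t_N$. It learns of each mark just before the element at that time arrives. For every $1\le a<b\le N$ it builds a *chunk* $C_{ab}\subseteq E[t_a,t_b)$ of size at most $c$.

Let $P_p$ be the union of the chunks of $p$ past pairs, chosen uniformly without replacement. Define $Q_q$ in the same way from the future pairs, independently given $I$. This randomness only defines finite weighted sums, which the process computes exactly.

**Chunks.** If $\Pr[(A,B)=(a,b)]=0$, put $C_{ab}=\emptyset$. Otherwise let $\mathbb E_{ab}$ denote expectation given $(A,B)=(a,b)$, and put
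$$V_{ab}(S)=\sum_p w_p\,\mathbb E_{ab}\,g(S\mid P_p).$$
Let $C_{ab}$ be the result of a run on $E[t_a,t_b)$ with objective $V_{ab}$ and budget $c$. This can be done online, because $V_{ab}$ involves only chunks completed before time $t_a$.

**Continuations.** At time $t_b$, consider every possible value $T$ of $Q_r$ given $(A,B)=(a,b)$. For each, start a run with objective $g(\cdot\mid T)$ and budget $k_r$, and continue it indefinitely. Its *solution* is $T\cup C$, where $C$ is the run's current best set. The solution uses only elements from time $t_{a+1}$ on. Its size is at most $rc+k_r$, which equals $k$ if $c=1$ and $k+2c$ otherwise.

The process has $O_\varepsilon(1)$ runs. It stores $O_\varepsilon(k)$ elements and makes $O_\varepsilon(1)$ oracle calls per arrival.

Put $K_{ab}(p,q)=\mathbb E_{ab}\,g(P_p\cup Q_q)$. Call a pair $(a,b)$ of positive probability **good** if
$$r\,V_{ab}(C_{ab})\le\Lambda(K_{ab})+\varepsilon.$$
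This can be tested on stored elements with $O_\varepsilon(1)$ oracle calls.

**Lemma 7.** For every stream and every choice of $N$ marks, some pair is good.

*Proof.* Fix the stream and the marks, and hence all chunks. Put $\widehat H(j)=\mathbb E\,g(Q_j)$.

Given an increasing sequence of $2j$ indices, split it into consecutive pairs and take the $g$-value of the union of their chunks. This defines a fixed $[0,1]$-valued function of the sequence. Lemma 6 therefore gives
$$|\mathbb E\,g(P_p\cup Q_q)-\widehat H(p+q)|\le\eta\qquad(p+q\le n),$$
$$|\mathbb E\,g(P_p\cup C_{AB})-\widehat H(p+1)|\le\eta\qquad(p<n).$$
Since $\Lambda$ is linear,
$$\mathbb E\big[rV_{AB}(C_{AB})-\Lambda(K_{AB})\big]\le\eta\Big(2r\sum w_p+\sum|y_{pq}|\Big)\le\varepsilon.\qquad∎$$

**Lemma 8.** Let $(a,b)$ be good, $t_a\le s\le t_{a+1}$, and $t\ge t_b$. Suppose $O\subseteq E[s,t]$ satisfies $|O|\le k$, $g(O)=1$ and $r=r(|O\cap E[s,t_b)|)$. Then at time $t$, some continuation of $(a,b)$ has a solution inside $E[s,t]$ with $g$-value at least $\alpha^*-4\varepsilon$.

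*Proof.* Put $O_1=O\cap E[s,t_b)$ and $O_2=O\setminus O_1$. Define
$$G(x,z,p,q)=\mathbb E_{ab}\,g(xO_1\cup zO_2\cup P_p\cup Q_q),$$
where $0X=\emptyset$ and $1X=X$.

To see that $G$ is admissible, realize $P_p$ and $Q_q$ as prefixes of independent random orderings of the past and future pairs. By symmetry, the increment from $p$ to $p+1$ equals the expected marginal value of the *last* past chunk in the ordering. By monotonicity and submodularity, this is nonnegative and nonincreasing in every coordinate. The same argument applies to $q$. The increments in $x$ and $z$ are expected marginal values of $O_1$ and $O_2$, so they have these properties too.

The weighted sum on the left of (2) equals $V_{ab}(O_1)$. By (3) and goodness,
$$V_{ab}(O_1)\le rV_{ab}(C_{ab})+r\delta\le\Lambda(K_{ab})+2\varepsilon.$$
So (2) gives $\mathrm{cost}_r(G)\ge\alpha^*-3\varepsilon$.

Since $|O_2|\le k_r$, Lemma 4 gives $g(O_2\mid T)\le2g(C\mid T)+\delta$ for each continuation. Equivalently,
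$$g(T\cup C)\ge\tfrac12\big(g(T)+g(T\cup O_2)\big)-\delta/2.$$
Averaged over $T=Q_r$, the right side is $\mathrm{cost}_r(G)-\delta/2$. ∎

### 3.3 Keeping a bounded number of checkpoints

Partition the elapsed time into intervals called *buckets*. Their left endpoints are the *checkpoints*. Each bucket owns $O_\varepsilon(1)$ runs, and we maintain the following property.

> **Invariant.** If $s$ lies in the bucket, $t$ is the present or any later time, and $E[s,t]$ is rich, then at time $t$ one of the bucket's runs has a solution inside $E[s,t]$ with $g$-value at least $\alpha^*-4\varepsilon$.

Each arrival $t$ creates a bucket $\{t\}$ with one run, whose objective is $g$ and whose budget is $k$. By Lemma 4 and $\alpha^*\le1/2$, this bucket satisfies the invariant.

For every $r\le R$ and every set $X$ of at most $N_r$ current checkpoints, we also maintain the order-$r$ process whose marks so far are exactly $X$. When a checkpoint is created, we copy each process that still needs marks and give the new mark to the copy. When a checkpoint is deleted, we discard the processes that use it.

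Let $N^*$ be large enough that every $2^{R+1}$-coloring of the triples of an $N^*$-set has a monochromatic subset of size $\max_{r\le R}N_r$. When there are $2N^*$ buckets, select every second checkpoint. Color each triple $\tau_1<\tau_2<\tau_3$ of selected checkpoints by the set of orders $r$ with this property: some fully marked order-$r$ process has a good pair $(a,b)$ with
$$(t_a,t_{a+1},t_b)=(\tau_1,\tau_2,\tau_3).$$

Take a monochromatic set of size $\max_r N_r$. For each $r$, Lemma 7 shows that some triple inside this set has $r$ in its color. So the common color is all of $\{0,\dots,R\}$.

Choose a triple of that color and merge all buckets in $[\tau_1,\tau_2)$. There are at least two such buckets. For each $r$, give the merged bucket copies of the continuations of one witnessing good pair, and discard the runs of the old buckets. Lemma 8, applied with $r=r(|O\cap E[s,\tau_3)|)$, proves the invariant for the merged bucket. The proof does not use the old buckets' guarantees, so errors do not accumulate.

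There are never more than $2N^*=O_\varepsilon(1)$ buckets. The structure thus stores $O_\varepsilon(k)$ elements and makes $O_\varepsilon(1)$ oracle calls per arrival.

To answer a query $s$, take the best solution of the bucket containing $s$. If it has more than $k$ elements, then $c\ge2$ and it contains $\lfloor1/(2\varepsilon)\rfloor$ disjoint groups of $2c$ elements. Delete the group whose removal loses least. The result is feasible, and by submodularity it loses only an $O(\varepsilon)$ fraction of the value.

### 3.4 Removing the guess

We create guesses lazily, as in [4, 1]. Let $\mu_t$ and $\Delta_t$ be the smallest and largest singleton values up to time $t$. Keep one structure for each power $v$ of $1+\varepsilon$ in $[\mu_t/4,\ k\Delta_t/\varepsilon]$, starting it when $v$ first enters this range. There are $O_\varepsilon(\log(2k\Phi))$ structures. On query $s$, ask each structure about the later of $s$ and its starting time, and return the best answer.

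Write $\mathrm{OPT}=\mathrm{OPT}(s,t)$ and consider the guess with
$$\frac{1-\varepsilon}{1+\varepsilon}\,\mathrm{OPT}<v\le(1-\varepsilon)\,\mathrm{OPT}.$$
It lies in the range at time $t$. Let $t_0$ be its starting time. If $t_0\le s$, then $E[s,t]$ is rich.

If $t_0>s$, then $\mu_{t_0-1}\le f(\{e_s\})\le4v$. So $v$ was above the range at time $t_0-1$, that is, $k\Delta_{t_0-1}<\varepsilon v$. The optimal elements that arrived before $t_0$ therefore contribute at most $\varepsilon\,\mathrm{OPT}$, and $E[t_0,t]$ is rich.

In both cases the answer has value at least $(\alpha^*-O(\varepsilon))\mathrm{OPT}$. Rescaling $\varepsilon$ proves Theorem 1. ∎

## 4. The lower bound

We turn a profile into a hard instance. The idea of hiding optimal elements among indistinguishable decoys comes from the insertion-only lower bounds [5, 6, 11].

### 4.1 A gadget for the late part

We need an insertion-only instance that is hard for all budgets at once. It has $\ell$ *phases*. Phase $i$ contains one special element $\omega_i$ and any number of interchangeable *phase decoys*.

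**Lemma 9.** There is a monotone submodular function $z$ on these elements, with values in $[0,1]$ and $z(\emptyset)=0$, such that the following hold as $\ell\to\infty$.

(a) $z(\{\omega_1,\dots,\omega_\ell\})=1-o(1)$.

(b) If $Y$ consists of decoys from phases at most $i$, then adding $\omega_i$ to $Y$ gives the same value as adding a new decoy from phase $i$.

(c) If $Y$ consists of $y=O(\ell)$ decoys, then $z(Y)\le\frac{y}{y+\ell}+o(1)$.

*Proof.* Put $\pi=\ell^{-1/2}$ and $Z=\ell+1/\pi$, and append infinitely many empty phases. Independently, let each decoy *fire* with probability $\pi$, and let a *reset* occur after each phase with probability $\pi$.

Let $b_i(Y)$ be the probability that some decoy of $Y$ in a phase $i'\le i$ fires and no reset occurs between phases $i'$ and $i$. This is a coverage function of $Y$. Hence so is
$$z(Y)=\frac1Z\sum_{i\ge1}\begin{cases}1&\text{if }\omega_i\in Y,\\ b_i(Y)&\text{otherwise.}\end{cases}$$
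The terms with $i>\ell$ sum to at most $1/\pi$. So $z\le1$, and (a) holds.

Suppose $Y$ has $s_i$ decoys in phase $i$, and put $u_i=1-b_i(Y)$. Then
$$u_1=(1-\pi)^{s_1},\qquad u_{i+1}=\big(\pi+(1-\pi)u_i\big)(1-\pi)^{s_{i+1}}.$$
In (b), adding $\omega_i$ gains $u_i/Z$. Adding a decoy raises $b_{i+h}$ by $\pi(1-\pi)^hu_i$ for each $h\ge0$, so it also gains $u_i/Z$.

For (c), the recurrence gives
$$1\ge u_{\ell+1}=(1-\pi)^y\prod_{i\le\ell}(1-\pi+\pi/u_i).$$
The function $u\mapsto\ln(1-\pi+\pi/u)$ is convex. By Jensen's inequality, the mean $\bar u$ of $u_1,\dots,u_\ell$ satisfies
$$\frac1{\bar u}\le1+\frac{(1-\pi)^{-y/\ell}-1}{\pi}=1+\frac y\ell+o(1).$$
Finally, $z(Y)\le1-\bar u+o(1)$. ∎

### 4.2 The objective function

By Theorem 3, which is proved independently in Section 5, we have $\alpha^*<1/2$. Fix a profile $G$ of order $r$ whose cost is below both $1/2$ and $\alpha^*+\varepsilon/4$. We first rule out two degenerate cases, using $F(0)+M(0)\ge1$.

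- If $r=0$ or $H\equiv0$, then (P2) gives $F(0)=0$. So $M\equiv1$ and the cost is $1/2$.
- If $M(0)=0$, then $F\equiv1$. So (P2) gives $H(r)\ge1-(1-1/r)^r>1/2$, and the cost exceeds $1/2$.

Hence $r\ge1$, $H\not\equiv0$ and $M(0)>0$. Put
$$\alpha=\frac{\widetilde M(1)+\widetilde H(1)}2,\quad D=\frac{\widetilde M(1)-\widetilde H(1)}2>0,\quad\lambda=\widetilde H'(1)>0,\quad\theta=\widetilde M'(1)\ge0,$$
and let $\kappa=D/(\lambda+\theta)$. By (1), $\alpha\le\alpha^*+\varepsilon/4$.

For $-1\le u\le\kappa$, concavity gives
$$\kappa\big(\widetilde H(1+u)-\alpha\big)+(\kappa-u)\big(\widetilde M(1+u)-\alpha\big)\le\kappa(\lambda u-D)+(\kappa-u)(D+\theta u)=-\theta u^2.$$
Therefore
$$\frac{\kappa\,\widetilde H(q)+y\,\widetilde M(q)}{\kappa+y}\le\alpha\qquad\text{whenever }q,y\ge0\text{ and }q+y=1+\kappa. \tag{4}$$

Now let $k\to\infty$. Put $j=\lfloor k/(r(1+\kappa))\rfloor$, $m=rj$ and $\ell=k-m$, so that $\ell/m\to\kappa$. With independent binomial variables, define
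$$G_j(x,z,p,q)=\mathbb E\,G\big(x,z,\mathrm{Bin}(p,1/j),\mathrm{Bin}(q,1/j)\big).$$
A difference of $G_j$ in $p$ or $q$ is $1/j$ times the expected corresponding difference of $G$. So $G_j$ is a profile of order $m$. For the same reason, the function
$$\beta(p)=H_j(p+1)-H_j(p)$$
has first differences $O(k^{-2})$ and second differences $O(k^{-3})$. By Poisson approximation, uniformly for $q\le k$,
$$H_j(q)=\widetilde H(q/m)+o(1),\qquad M_j(q)=\widetilde M(q/m)+o(1). \tag{5}$$
Extend $G_j$ bilinearly to $x,z\in[0,1]$. Let $\chi(u)=\eta\ln(1+u/m)$, where $\eta\ln(2+\kappa)=\varepsilon/4$.

The ground set consists of $m$ *early special elements*, any number of *past decoys* and *future decoys*, and the gadget of Lemma 9. Suppose $S$ contains $i$ early special elements, $p$ past decoys, $q$ future decoys, and the gadget elements $Y$. Define
$$f_0(S)=G_j\Big(\frac{(i-1)_+}{m},\,z(Y),\,p,\,q\Big)+\mathbf 1[i\ge1]\,\beta(p)+\chi(i+p+q),\qquad f=\min\{f_0,1\}.$$

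**Lemma 10.** For large $k$, the function $f$ is monotone and submodular.

*Proof.* It suffices to check the inequalities for adding one or two elements to a set $S$. If $\chi(i+p+q)\ge1$, then $f=1$ on all supersets of $S$. Otherwise $i+p+q=O(k)$. In that range $\chi$ has first differences $\Omega(1/k)$ and second differences at most $-\Omega(1/k^2)$. We check the inequalities there for $f_0$, since truncation at $1$ preserves them.

Consider the first two terms of $f_0$. The marginal value of an early special element is $\beta(p)$ when $i=0$. When $i\ge1$, it is
$$\frac{G_j(1,z(Y),p,q)-G_j(0,z(Y),p,q)}{m}\le\frac{F_j(p)-H_j(p)}m\le\beta(p).$$
This marginal is nonnegative and nonincreasing in $S$. That settles every inequality in which an early special element is added.

Now fix $i$. The first term is affine in $z$, with a nonnegative slope that is nonincreasing in $p$ and $q$. It is also monotone with diminishing increments in $(p,q)$. Since $z$ is monotone and submodular, the first term is monotone and submodular in the remaining elements.

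The second term depends only on $p$. Its first differences $O(k^{-2})$ and second differences $O(k^{-3})$ are dominated by those of $\chi$. ∎

We have $f(\emptyset)=0$, and every singleton has value $\Theta_\varepsilon(1/k)$. So $\Phi=O_\varepsilon(1)$. We will use four further properties.

1. On sets of past and future decoys, $f$ depends only on the size of the set, by (P1).
2. On top of past decoys alone, one early special element has exactly the same marginal value as one more past decoy, by the definition of $\beta$.
3. The $m+\ell=k$ special elements together have value at least $(1-1/m)\,\ell/Z=1-o(1)$.
4. Any set of at most $k$ future decoys and phase decoys has value at most $\alpha^*+\varepsilon/2+o(1)$.

To prove property 4, suppose the set has $q$ future decoys. Its value is at most $(1-z)H_j(q)+zM_j(q)+\chi(k)$, where $z\le\frac{k-q}{k-q+\ell}+o(1)$ by Lemma 9(c). Since $M_j\ge H_j$, inequalities (4) and (5) bound this by $\alpha+\varepsilon/4+o(1)$.

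### 4.3 The stream

Let $J=\lfloor\sqrt W/k\rfloor$, which we may assume is positive, and let $L=kJ$. The stream has three parts.

- **Part I** has $J$ blocks, each made of $m$ segments of length $L$. Choose one block uniformly at random. In each of its segments, put an early special element at an independent uniform position. All other elements up to the end of this block are past decoys. The later blocks consist of future decoys.
- **Part II** has $\ell$ segments of length $L$, which are the phases of the gadget. Each $\omega_i$ is at an independent uniform position in its phase.
- **Part III** consists of future decoys. It ends when the window begins at the first element of the chosen block.

Parts I and II have total length $mJL+\ell L\le k^2J^2\le W$. So the final window contains all $k$ special elements. Elements are named only by their positions.

Consider an algorithm that keeps at most $\sigma\le\varepsilon J/8$ elements between arrivals, and fix its random bits. Define the *ideal execution* by replacing each special element with a decoy of the type used in its segment. This execution is independent of the special positions within the segments. By property 1, its behavior during Part I is also independent of the chosen block.

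Consider two bad events for the ideal execution.

- Some special position is still stored at the end of its segment. This has probability at most $k\sigma/L=\sigma/J$.
- Some element of the chosen block is stored at the end of Part I. This has probability at most $\sigma/J$.

Suppose neither event occurs. Then the real and ideal executions agree, by induction on the oracle calls. Indeed, a call can involve only the special element of the current segment, if there is one. Property 2 in Part I, and Lemma 9(b) in Part II, show that the answer is unchanged.

At the end, the blocks before the chosen one have expired, and the chosen block and all special elements have been forgotten. The output therefore consists of future decoys and phase decoys. By property 4, its expected value is at most
$$\alpha^*+\varepsilon/2+2\sigma/J+o(1)\le\alpha^*+3\varepsilon/4+o(1).$$
By property 3, the optimum is $1-o(1)$. Averaging over the random bits and then fixing an instance proves Theorem 2. ∎

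## 5. Proof of Theorem 3

### 5.1 Every profile costs at least $0.46$

Profiles of order $0$ cost $1/2$. For the others we pass to $\widetilde G$ and drop the tildes. By (1), it suffices to prove $H(1)+M(1)\ge0.92$. The functions $H,F,M$ are concave and nondecreasing.

For $0\le p\le3$,
$$H(p)+H'(p)\ge F(p)\ge(1-p/3)F(0)+(p/3)F(3).$$
Multiply by $e^{p-0.7}$ and integrate over $[0,0.7]$. With $b=(e^{-0.7}-0.3)/3=0.06552\ldots$, this gives
$$H(0.7)\ge(1-e^{-0.7}-b)F(0)+bF(3).$$
Since $1-e^{-0.7}-b=0.43788\ldots$, we obtain
$$0.505\,F(0)+0.075\,F(3)\le1.155\,H(0.7). \tag{6}$$

Write $N(p,q)=G(0,1,p,q)$. Admissibility and (P1) give
$$M(q)\ge N(p,q)-\big(H(p+q)-H(q)\big),\qquad N(p,0)\ge1-F(p)+H(p)\ge1-H'(p). \tag{7}$$
In particular,
$$M(0)\ge1-F(0),\qquad M(3.55)\ge1-F(3)+H(3)-H(6.55)+H(3.55). \tag{8}$$

For $q\le Q$, concavity and monotonicity give $N(p,q)\ge(1-q/Q)N(p,0)+(q/Q)H(Q)$. Insert this into (7) and average over $p\in[0.7,1]$. With $\rho=(H(1)-H(0.7))/0.3$, Jensen's inequality yields
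$$M(q)\ge\Big(1-\frac qQ\Big)(1-\rho)+\frac qQH(Q)-\big(H(q+0.85)-H(q)\big). \tag{9}$$

The weights in the next inequality sum to $1$, and the weighted mean of the arguments is $0.9965$. Hence
$$M(1)\ge0.505M(0)+0.16M(1)+0.155M(1.85)+0.105M(2.7)+0.075M(3.55).$$
Apply (8) to the first and last terms on the right. Apply (9) to the three middle terms, with
$$Q=\frac{0.16+0.155\cdot1.85+0.105\cdot2.7}{0.08}>9.$$
Using $H(Q)\ge H(6.55)\ge H(3.55)$ and (6), we get
$$M(1)\ge0.92-1.155H(0.7)+0.075H(3)+0.08H(3.55)-\Gamma. \tag{10}$$
Here $\Gamma=0.34\rho+0.16d_1+0.155d_2+0.105d_3$, where $d_1,d_2,d_3$ are the increments of $H$ over $[1,1.85]$, $[1.85,2.7]$ and $[2.7,3.55]$.

By concavity, $d_1\le0.85\rho$ and $d_3\le3(H(3)-H(2.7))$. Therefore
$$\begin{aligned}\Gamma&\le0.3465\rho+0.155(d_1+d_2)+0.08d_3+0.075\big(H(3)-H(2.7)\big)\\&=H(1)-1.155H(0.7)+0.075H(3)+0.08H(3.55).\end{aligned}$$
Substituting into (10) gives $M(1)\ge0.92-H(1)$, as required.

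### 5.2 A profile of cost below $0.483$

Let $h=h_0+h_1$, where
$$h_0(u)=\tfrac12(7-u)_+^2,\qquad h_1(u)=\tfrac72(e^y-1-y)-\tfrac12y^2\quad\text{with }y=(\tfrac78-u)_+.$$
Both functions are nonnegative, nonincreasing and convex. Put $a=1.72$ and $b=21/8$, and define for real $p,q\ge0$
$$\varphi(p,q)=h_0(p+q)-h_0(p+\max\{q,b\}),\qquad\psi(p,q)=h_0(p+q)-h_0(\max\{p,a\}+q).$$
Set $G(1,1,p,q)=1$ and
$$G(0,0,p,q)=1-\frac{h(p+q)}{h(0)},\quad G(1,0,p,q)=1-\frac{\varphi(p,q)}{h(0)},\quad G(0,1,p,q)=1-\frac{\psi(p,q)}{h(0)}.$$

**Admissibility.** We have $\psi(p,q)=\int_p^\infty\mathbf 1[u<a]\,(7-u-q)_+\,du$. So $\psi$ is nonnegative, nonincreasing and convex in each variable, and it has nonnegative mixed differences. The same holds for $\varphi$. By their definitions, $h(p+q)-\varphi$ and $h(p+q)-\psi$ are nonnegative and nonincreasing. It remains to check the condition between $x$ and $z$, namely
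$$\varphi(p,q)+\psi(p,q)\le h(p+q).$$
This is immediate if $p\ge a$ or $q\ge b$, since one term then vanishes. Otherwise,
$$\varphi+\psi-h_0(p+q)=(a-p)(b-q)-\tfrac12(7-a-b)^2.$$

Put $u=p+q$. If $u\le0.9$, then $q<b-a$, so the right side is at most
$$ab-au-\tfrac12(2.655)^2<1-1.72u.$$
The tangent to $h_1$ at $3/8$ gives $h_1(u)\ge1.059-1.771u$, which exceeds $1-1.72u$ on $[0,0.9]$. If $u>0.9$, the right side is negative, because it is negative at $u=0.9$ and decreases in $p$ and $q$. Hence $G$ is admissible.

**The condition $F\le H+H'$.** This condition reads
$$h_1(p)+\tfrac12\big(\tfrac{35}8-p\big)_+^2\le(7-p)_+-h_1'(p).$$
For $p\le7/8$, both sides equal $\frac72e^{7/8-p}+\frac{21}8$. On $[7/8,35/8]$, the left side is convex, the right side is linear, and the inequality holds at both endpoints. For $p\ge35/8$, the left side is zero.

**Cost.** We have $h(1)=18$, $\psi(0,1)=8.8408$ and $h(0)<25.951$. So
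$$\frac{H(1)+M(1)}2=1-\frac{h(1)+\psi(0,1)}{2h(0)}<1-\frac{26.8408}{51.902}<0.4829.$$

**Discretization.** Sample $G$ at the points $(p/K,q/K)$ with $p,q\in\mathbb Z_{\ge0}$. The difference $F-H$ vanishes outside $[0,35/8]$. The derivative $H'$ is Lipschitz, and it is bounded away from zero on that interval. So the sampled function satisfies (P2) for some order $r=K+O(1)$. As $K\to\infty$, its cost tends to $(H(1)+M(1))/2$. Therefore $\alpha^*<0.483$. ∎

## References

1. A. Epasto, S. Lattanzi, S. Vassilvitskii, M. Zadimoghaddam. Submodular optimization over sliding windows. WWW 2017. arXiv:1610.09984.
2. J. Chen, H. L. Nguyen, Q. Zhang. Submodular maximization over sliding windows. arXiv:1611.00129.
3. M. Borassi, A. Epasto, S. Lattanzi, S. Vassilvitskii, M. Zadimoghaddam. Better sliding window algorithms to maximize subadditive and diversity objectives. PODS 2019.
4. A. Badanidiyuru, B. Mirzasoleiman, A. Karbasi, A. Krause. Streaming submodular maximization: massive data summarization on the fly. KDD 2014.
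5. A. Norouzi-Fard, J. Tarnawski, S. Mitrović, A. Zandieh, A. Mousavifar, O. Svensson. Beyond 1/2-approximation for submodular maximization on massive data streams. ICML 2018. arXiv:1808.01842.
6. M. Feldman, A. Norouzi-Fard, O. Svensson, R. Zenklusen. The one-way communication complexity of submodular maximization with applications to streaming and robustness. STOC 2020. arXiv:2003.13459.
7. S. Lattanzi, S. Mitrović, A. Norouzi-Fard, J. Tarnawski, M. Zadimoghaddam. Fully dynamic algorithm for constrained submodular optimization. NeurIPS 2020. arXiv:2006.04704.
8. V. Braverman, R. Ostrovsky. Smooth histograms for sliding windows. FOCS 2007.
9. S. K. Jakobsen. A numbers-on-foreheads game. arXiv:1502.02849.
10. S. K. Jakobsen, T. B. Sørensen, V. Conitzer. Timeability of extensive-form games. arXiv:1502.03430.
11. C.-C. Huang, N. Kakimura, S. Mauras, Y. Yoshida. Approximability of monotone submodular function maximization under cardinality and matroid constraints in the streaming model. arXiv:2002.05477.
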